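\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\st}[1]{\bigskip\noindent\textbf{#1 .-}}
\begin{document}

\title{Sharp resolvent growth and resonances\\ for waves trapped between two convex polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract .-} Outside two disjoint convex polyhedra, the cut-off Dirichlet resolvent is $O(k^{1/2})$. This power is attained exactly when two parallel facets face each other, and resonances then approach the real axis at the rate $k^{-3/2}$. For two rectangles we compute the leading coefficient of the resonance widths. It oscillates, and Vainshtein's formula gives only its mean value.

\section{Introduction}

Two flat mirrors facing each other form the simplest laser cavity. They are also a standard test for high frequency numerical scattering (see \cite{FL}, \cite{Va}, \cite{CSGS}).

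\bigskip

Let $K\subset\R^d$, $d\geq2$, be a compact Lipschitz obstacle with connected complement $\Omega$. For $k>0$ and $f\in L^2(\Omega)$ with bounded support, let $u=R(k)f$ be the outgoing solution of
\begin{equation}
-\Delta u-k^2u=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega. \tag{1.1}
\end{equation}
We study the norm of $\chi R(k)\chi$ on $L^2(\Omega)$, where $\chi\in C_0^\infty(\R^d)$. For smooth obstacles it is $O(k^{-1})$ when no ray is trapped, and it grows at most exponentially in all cases \cite{B1}. For two strictly convex bodies only a logarithm is lost \cite{I1}, \cite{B2}. If their curvature degenerates, resonances may converge to the real axis \cite{I2}.

\bigskip

Two squares or two cubes with parallel sides trap a whole cylinder of rays. This is called parabolic trapping. For a class of obstacles containing these examples, Chandler-Wilde, Spence, Gibbs and Smyshlyaev \cite{CSGS} proved that
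\begin{equation}
\|\chi R(k)\chi\|\leq Ck,\qquad\limsup_{k\to\infty}\|\chi R(k)\chi\|>0. \tag{1.2}
\end{equation}
To our knowledge, this gap of a full power of $k$ has remained open, even for two squares. The smooth analogue suggests the exponent $0$: on the warped products of \cite{C}, a polynomially bounded resolvent is $O(k^\varepsilon)$ for every $\varepsilon>0$. Related estimates for a rectangular groove in a ground plane are found in \cite{BY}. We show that the correct exponent is $1/2$ in every dimension, so that neither side of (1.2) is sharp.

\bigskip

The resonances responsible for this growth were predicted in 1963 by Vainshtein \cite{Va}. For thin strip mirrors of width $2a$ at distance $\pi$, his formal Wiener-Hopf analysis gives
\begin{equation}
\lambda^2\approx n^2+\Big(\frac{m\pi}{2a}\Big)^2\Big(1-\frac{\sqrt{2\pi}}{a\sqrt n}\,\sigma_V\Big),\qquad\sigma_V=-e^{i\pi/4}\,\frac{\zeta(1/2)}{\sqrt\pi}, \tag{1.3}
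\end{equation}
where $\zeta$ is Riemann's function. See \cite{BGI} for the status of this formula in the paraxial model of Fox and Li, and \cite{LBK} for a heuristic prediction of the same power of $n$ in billiards. We prove that, for two rectangles, (1.3) holds once $\sigma_V$ is replaced by an explicit non-constant almost periodic function of $\sqrt n$, whose mean is $\sigma_V$.

\bigskip

Our starting point is an idea of Phung \cite{P1}, \cite{P2}. He observes a wave trapped between two parallel faces by means of Gaussian beams reflected on these faces. The sum over the reflections is controlled by the dispersion of the one dimensional Schr\"odinger equation, and the result is an observation inequality with an unspecified polynomial loss. We place the sum over the reflections inside a logarithm. The $p$-th round trip then has weight $1/p$, dispersion supplies a factor $p^{-1/2}$, and the series converges. Through Szeg\H{o}'s inequality, this bounds the reflected beam at the rim of the mirrors with no loss.

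\bigskip

Section 2 collects background on the Helmholtz equation, and Section 3 states the results. Section 4 derives the first two theorems from a description of the trapped mode, which Section 5 reduces to an estimate at the rim. That estimate is proved in Section 6. Section 7 treats (1.3), using two appendices on complex analysis.

\section{The Helmholtz equation outside an obstacle}

Fix $\chi_0,\chi_1\in C_0^\infty(\R^d)$ with $\chi_0=1$ near the convex hull of $K$ and $\chi_1=1$ near the support of $\chi_0$. Choose $\rho_0$ so that the open ball $B_{\rho_0}$ contains the supports of $\chi$ and $\chi_1$. Put $\rho=2\rho_0+6$ and $\Omega_\rho=\Omega\cap B_\rho$. We write $\|\cdot\|_0$ for the norm of $L^2(\Omega\cap B_{\rho_0})$. All sources $f$ are supported in $B_{\rho_0}$.

\subsection{Resolvent and resonances}

The following facts are standard (see \cite{SZ}, \cite{DZ}). The resolvent continues meromorphically to $\re\lambda>0$, without real poles. Its poles are the resonances. For any cut-off $\psi$, the free resolvent satisfies
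\begin{equation}
\|\psi R_0(\lambda)\psi\|_{L^2\to H^j}\leq C|\lambda|^{j-1},\qquad j=0,1,\quad\re\lambda\geq1,\quad|\im\lambda|\leq2. \tag{2.1.1}
\end{equation}
Let $f^\circ$ be supported in the convex hull of $K$. A solution of $-(\Delta+\lambda^2)u^\circ=f^\circ$ vanishing on $\partial\Omega$ is outgoing if $(1-\chi_1)u^\circ=R_0(\lambda)[\Delta,\chi_1]u^\circ$. Away from the poles, the only such solution is $R(\lambda)f^\circ$. At a pole there is a non-zero outgoing solution with $f^\circ=0$, called a resonant state.

\bigskip

A classical gluing argument (compare \cite{Vo}) brings us back to real frequencies.

\st{Lemma 2.1} \textit{Let $k\geq3$, $|\lambda-k|\leq1$, and let $u^\circ$ be outgoing as above. There is $f$ such that $u=R(k)f$ equals $u^\circ$ near the convex hull of $K$, and}
\begin{equation}
\|f-f^\circ\|+k\|u-u^\circ\|_0\leq C|\lambda^2-k^2|\,\|u^\circ\|_0. \tag{2.1.2}
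\end{equation}

Proof .- Let $q=[\Delta,\chi_1]u^\circ$. Interior elliptic estimates give $\|q\|\leq Ck\|u^\circ\|_0$. By (2.1.1) and Cauchy's estimate, $e=(R_0(k)-R_0(\lambda))q$ satisfies $k\|e\|_0+\|\nabla e\|_0\leq Ck|\lambda-k|\,\|u^\circ\|_0$. The function $u=u^\circ+(1-\chi_0)e$ equals $R_0(k)q$ outside $B_{\rho_0}$. It solves (1.1) with $f=f^\circ+(\lambda^2-k^2)\chi_1u^\circ+[\Delta,\chi_0]e$.

\subsection{Flux and Rellich's identity}

Let $k$ be real and large, and let $u=R(k)f$. Define
\[
\Phi=\im\int_{\partial B_\rho}\bar u\,\partial_ru=\im\int_\Omega u\bar f,\qquad N^2=k\Phi+\|f\|^2,\qquad\mathcal B=\int_{\partial B_\rho}(|\nabla u|^2+k^2|u|^2).
\]
Then $0\leq\Phi\leq\|f\|\,\|u\|_0$. By \cite[Proposition 2.2]{B1}, $\mathcal B$ is bounded by $Ck\Phi$ plus $Ce^{-ck}$ times the same integral over $\partial B_{\rho_0+1}$. With interior elliptic estimates, this gives
\begin{equation}
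\mathcal B\leq Ck\Phi+Ce^{-ck}\|u\|^2_{L^2(\Omega_\rho)}. \tag{2.2.1}
\end{equation}

Let $\nu$ be the unit normal pointing out of $K$, and let $\mathcal L=|\nabla u|^2-k^2|u|^2$. One has $\partial_\nu u\in L^2(\partial K)$. For any real Lipschitz vector field $Z$, Rellich's identity reads
\begin{equation}
\int_{\Omega_\rho}\Big(2\re\sum_{i,l}\partial_iZ_l\,\partial_iu\,\partial_l\bar u-\mathcal L\operatorname{div}Z\Big)+\int_{\partial K}(Z\cdot\nu)|\partial_\nu u|^2=2\re\int_{\Omega_\rho}f\,Z\cdot\nabla\bar u+O\big(\mathcal B\sup_{\partial B_\rho}|Z|\big). \tag{2.2.2}
\end{equation}
See \cite[Section 2]{CSGS} for Lipschitz domains and smooth $Z$. Lipschitz fields follow by mollification.

\section{Geometric setting and main results}

From now on, $K=K_0\cup K_1$, where $K_0,K_1$ are disjoint compact convex polyhedra with non-empty interiors. We write points as $(x,y)\in\R^{d-1}\times\R$. After a similarity, a shortest segment from $K_0$ to $K_1$ joins $(0,0)$ to $(0,\pi)$. The bodies then lie on either side of the slab $S=\R^{d-1}\times(0,\pi)$. Set
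\[
\Sigma_0=\{x;\ (x,0)\in K_0\},\qquad\Sigma_1=\{x;\ (x,\pi)\in K_1\},\qquad\Sigma=\text{the interior of }\Sigma_0\cap\Sigma_1 .
\]
Thus $\Sigma\neq\emptyset$ means that two parallel facets face each other. In that case we call them the mirrors, and we choose the origin in $\Sigma$.

\st{Theorem 3.1} \textit{For any $\chi\in C_0^\infty(\R^d)$ there is $C>0$ such that}
\begin{equation}
\|\chi R(k)\chi\|\leq Ck^{1/2}\qquad\forall k\geq1. \tag{3.1}
\end{equation}
\textit{If $\Sigma=\emptyset$, this norm is bounded. If $\Sigma\neq\emptyset$, $\chi=1$ on $\Sigma\times(0,\pi)$, and $\mu$ is a Dirichlet eigenvalue of $-\Delta_x$ on $\Sigma$, then there is $c>0$ such that, for all large integers $n$,}
\begin{equation}
\|\chi R(k_n)\chi\|\geq ck_n^{1/2},\qquad k_n=\sqrt{n^2+\mu}. \tag{3.2}
\end{equation}

\st{Theorem 3.2} \textit{There is $c>0$ such that every resonance with large real part satisfies $\im\lambda\leq-c(\re\lambda)^{-3/2}$. If $\Sigma\neq\emptyset$ and $\mu$ is as above, then for all large $n$ there is a resonance $\lambda_n$ with}
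\begin{equation}
\lambda_n^2=n^2+\mu+O(n^{-1/2}). \tag{3.3}
\end{equation}
\textit{In particular, $-\im\lambda_n$ lies between two positive multiples of $n^{-3/2}$.}

\bigskip

The last statement needs more notation. On the half-plane $\Pi=\{s;\ \im(e^{i\pi/4}s)>0\}$, let
\[
\mathcal K(s)=\exp\Big(\frac1{2\pi i}\int_\R\frac{\log(1-e^{-t^2})}{t-e^{i\pi/4}s}\,dt\Big).
\]
Put $s_j=\sqrt{2\pi j}$. Define a vector $P\in\ell^2$, a matrix $M$ and a diagonal matrix $E=E_m(t)$, all indexed by positive integers, by
\[
P_j=\frac{\mathcal K(s_j)}{s_j^{3/2}},\qquad M_{jl}=\frac{i\,\mathcal K(s_j)\mathcal K(s_l)}{2\sqrt{s_js_l}\,(s_j+s_l)},\qquad E_{jj}=(-1)^me^{it\sqrt j}.
\]
By Appendix A, the matrix $(|M_{jl}|)$ has norm less than one on $\ell^2$. We may therefore set
\begin{equation}
\sigma_m(t)=\sigma_V+\tfrac12\,P^TE(1-ME)^{-1}P. \tag{3.4}
\end{equation}

\st{Theorem 3.3} \textit{Let $K_0=[-a,a]\times[-b,0]$, $K_1=[-a,a]\times[\pi,\pi+b]$ and $\mu=(m\pi/2a)^2$, where $m\geq1$ is a fixed integer. Any resonances satisfying (3.3) obey}
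\begin{equation}
\lambda_n^2=n^2+\mu\Big(1-\frac{\sqrt{2\pi}}{a\sqrt n}\,\sigma_m(4a\sqrt n)+o(n^{-1/2})\Big). \tag{3.5}
\end{equation}
\textit{The sequence $\sigma_m(4a\sqrt n)$ has Ces\`aro mean $\sigma_V$, but its imaginary part has no limit.}

\st{Remark 3.4} Lemma 4.1 below gives the bound $O(k)$ for any two disjoint convex bodies. We do not determine the sharp exponent for that larger class, nor for the whole class considered in \cite{CSGS}.

\section{Proof of Theorems 3.1 and 3.2}

Since there are no real poles, we may suppose $k$ large. Let $u=R(k)f$. We begin with a Morawetz estimate in the spirit of \cite{CSGS}, with a vector field adapted to two convex bodies. Let $Z(z)$ be $z$ minus its nearest point on the segment $\{0\}\times[0,\pi]$. By convexity, $Z\cdot\nu\geq0$ on $\partial K$.

\st{Lemma 4.1} \textit{We have}
\begin{equation}
\int_{\Omega_\rho}(|u|^2+|\nabla_xu|^2)+\int_{\Omega_\rho\setminus S}(|\partial_yu|^2+k^2|u|^2)+\int_{\partial K}(Z\cdot\nu)|\partial_\nu u|^2+\mathcal B\leq CN^2. \tag{4.1}
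\end{equation}

Proof .- Add to (2.2.2) the identity $\int_{\Omega_\rho}\mathcal L=\re\int f\bar u+O(\mathcal B)$, multiplied by $d-1$. The interior integrand becomes $2|\nabla_xu|^2$ in $S$ and $|\nabla u|^2+k^2|u|^2$ outside $S$. Integrating $\partial_{x_1}(x_1|u|^2)$ gives $\int_{\Omega_\rho}|u|^2\leq C\int_{\Omega_\rho}|\nabla_xu|^2+C\mathcal B$. Since $Z$ is horizontal in $S$, the left side $X$ of (4.1) satisfies $X\leq C\|f\|X^{1/2}+C\mathcal B$. We conclude by (2.2.1).

\bigskip

Let $n$ be an integer nearest to $k$. Put $\phi_j(y)=\sqrt{2/\pi}\sin jy$, and write $q_j(x)=\int_0^\pi q(x,y)\phi_j(y)\,dy$ for a function $q$ on $S$.

\st{Proposition 4.2} \textit{Suppose $\Sigma\neq\emptyset$. There is $U\in L^2(\Sigma)$ such that}
\begin{align}
\|u-1_{\Sigma\times(0,\pi)}U\phi_n\|_0&\leq Ck^{-1/2}N, \tag{4.2}\\
\|U\|_{L^2(\Sigma)}&\leq C\big(k^{-1/4}N+\|f\|\big), \tag{4.3}
\end{align}
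\textit{and, for all $\psi\in H^2(\Sigma)\cap H_0^1(\Sigma)$,}
\begin{equation}
\Big|\int_\Sigma U\,(\Delta_x+k^2-n^2)\psi+\int_\Sigma f_n\psi\Big|\leq C\big(k^{-3/4}N+k^{-1/2}\|f\|\big)\|\psi\|_{H^2}. \tag{4.4}
\end{equation}

This is proved in Section 5. We first draw its consequences.

\bigskip

\textit{Theorem 3.1 when $\Sigma\neq\emptyset$.} By (4.2) and (4.3),
\[
\|u\|_0^2\leq C\big(k^{1/2}\Phi+\|f\|^2\big)\leq C\big(k^{1/2}\|f\|\,\|u\|_0+\|f\|^2\big).
\]
Hence $\|u\|_0\leq Ck^{1/2}\|f\|$, which gives (3.1).

Next let $\varphi$ be a real normalized eigenfunction for $\mu$. Take $k=k_n$, $f=1_{\Sigma\times(0,\pi)}\varphi\phi_n$ and $\psi=\varphi$. Then (4.4) gives $N\geq ck^{3/4}$, that is $\im\int u\bar f=\Phi\geq ck^{1/2}$. This proves (3.2).

\bigskip

\textit{Theorem 3.1 when $\Sigma=\emptyset$.} Let $d_i(x)=\dist(x,\Sigma_i)$. For $C_0$ large, $d_0(x)+C_0y\leq0$ at the vertices of $K_0$, hence on $K_0$. We use a vertical field with a quadratic weight, as in \cite{BHW}:
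\[
Z=\theta e_y,\qquad\theta=-(\pi-y)_+\big(d_0(x)+C_0\min(y,0)\big)_+^2 .
\]
It vanishes on $K$. In $S$ we have $\partial_y\theta=d_0^2$ and $|\nabla_x\theta|\leq Cd_0$. By (2.2.2) and (4.1),
\[
\int_{S\cap B_\rho}d_0^2\,(|\partial_yu|^2+k^2|u|^2)\leq CN^2+CN\|d_0\partial_yu\|_{L^2(S\cap B_\rho)}.
\]
So $\|d_0u\|_{L^2(S\cap B_\rho)}\leq CN/k$, and the same holds for $d_1$.

After a rotation, $\Sigma_0\cap\Sigma_1\subset\{x_1=0\}$. For intersecting polyhedra, $\dist(x,\Sigma_0\cap\Sigma_1)\leq C(d_0+d_1)$ by Hoffman's bound \cite{H}. Thus $|x_1|\leq C(d_0+d_1)$. Let
\begin{equation}
v=\chi_2(x)u,\qquad\chi_2\in C_0^\infty(\{|x|<\rho_0+1\}),\quad\chi_2=1\ \text{ for }|x|\leq\rho_0. \tag{4.5}
\end{equation}
In $L^2(S)$ we get $\|v\|^2\leq2\|x_1v\|\,\|\partial_{x_1}v\|\leq CN^2/k$. With (4.1), this gives $\|u\|_0^2\leq C(\Phi+\|f\|^2)$, whence $\|u\|_0\leq C\|f\|$.

\bigskip

\textit{Theorem 3.2.} Let $u^\circ$ be a resonant state with $|\im\lambda|\leq c_0$, $c_0$ small, and let $k=\re\lambda$. By Lemma 2.1 and the above,
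\[
\tfrac12\|u^\circ\|_0\leq\|u\|_0\leq Ck^{1/2}\|f\|\leq Ck^{3/2}|\im\lambda|\,\|u^\circ\|_0 .
\]
This is the first assertion.

Now let $k=k_n$ and $r=Ak^{-1/2}$. The constants below do not depend on $A\geq1$, provided $n$ is large in terms of $A$. Suppose that the disc $|\lambda^2-k^2|\leq r$ contains no resonance. For $\lambda$ on its boundary, put
\[
f^\circ=1_{\Sigma\times(0,\pi)}\varphi\phi_n,\qquad u^\circ=R(\lambda)f^\circ,\qquad Y=1+r\|u^\circ\|_0,
\]
and take $u,f$ from Lemma 2.1. Then $\|f\|\leq CY$ and $\Phi\leq CY^2/r$, so $N\leq CA^{-1/2}k^{3/4}Y$. On $\Sigma$ we have $f_n=\varphi+(\lambda^2-k^2)u_n$.

Let $\mathcal P$ be the orthogonal projection on the eigenspace of $\mu$. Taking $\psi$ in this eigenspace in (4.4), we find
\begin{equation}
\|\varphi+(\lambda^2-k^2)\mathcal Pu_n\|\leq CA^{-1/2}Y. \tag{4.6}
\end{equation}
As $\Sigma$ is convex, the inverse of $\Delta_x+\mu$ maps $\ker\mathcal P$ boundedly into $H^2\cap H^1_0$. So (4.4) also gives
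\begin{equation}
\|(1-\mathcal P)U\|\leq C\big(\|f\|+k^{-3/4}N\big). \tag{4.7}
\end{equation}
By (2.1.2), (4.2) and (4.7), $\|u^\circ\|_0\leq C(\|\mathcal Pu_n\|+k^{1/4}Y)$. Together with (4.6), this yields
\[
Y\leq C+C\big(A^{-1/2}+Ak^{-1/4}\big)Y.
\]
For $A$ large, and then $n$ large, we obtain $Y\leq C$. Increasing $A$ if necessary, (4.6) shows that
\[
\big|1+(\lambda^2-k^2)\langle R(\lambda)f^\circ,f^\circ\rangle\big|\leq\tfrac12
\]
on the boundary of the disc. This holomorphic function equals $1$ at the centre, which contradicts the maximum principle. Hence (3.3) holds.

\section{Proof of Proposition 4.2}

Extend the function $v$ of (4.5) by zero inside $K$. For $-1<y<\pi+1$, it satisfies
\begin{equation}
(\Delta+k^2)v=-F+\partial_\nu u\,d\sigma_{\partial K},\qquad F=f-[\Delta,\chi_2]u. \tag{5.1}
\end{equation}
In this region, $v$, $\nabla_xv$ and $F$ are $O(N)$ in $L^2$ by (4.1). Let $g_0,g_1$ be the traces of $v$ at $y=0$ and $y=\pi$. They vanish on $\Sigma$. The energy identity gives $\|\nabla u\|_{L^2(\Omega_\rho)}\leq CkN$, so that $\|g_i\|\leq CkN$.

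A hat denotes the Fourier transform in $x$, with kernel $e^{-ix\cdot\xi}$. Put
\[
\Lambda=k^{2/3},\qquad|q|_\Lambda=\|\widehat q\,\|_{L^2(|\xi|\leq\Lambda)},\qquad D(x)=\dist(x,\R^{d-1}\setminus\Sigma).
\]
Fix an even $\varrho\in C_0^\infty(\{|x|<1\})$ with $\widehat\varrho>0$ and $\widehat\varrho(0)=1$. Let $\Gamma$ be the Fourier multiplier with symbol
\[
\gamma(\xi)=e^{-4\,\xi\cdot\xi/k}\;\widehat\varrho(\xi/\sqrt k).
\]
The estimate at the rim is the following.

\st{Proposition 5.1} \textit{We have}
\begin{align}
|g_0|_\Lambda+|g_1|_\Lambda&\leq CN/k, \tag{5.2}\\
\|e^{-\sqrt kD}\,\partial_x^\alpha\Gamma v\|_{L^2(S)}&\leq Ck^{|\alpha|/2}N/k\qquad\text{for }|\alpha|\leq1. \tag{5.3}
\end{align}

Its proof occupies Section 6. Granting it, we show that $U=\Gamma v_n$ has the required properties. We regard $U$ as a Schwartz function on $\R^{d-1}$. It satisfies (5.3) in $L^2(\R^{d-1})$.

\bigskip

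Integration by parts in $y$ gives
\begin{equation}
-(\Delta_x+k^2-j^2)v_j=F_j+\phi_j'(0)g_0-\phi_j'(\pi)g_1. \tag{5.4}
\end{equation}
For $j\neq n$ and $|\xi|^2\leq k/4$, we have $|k^2-j^2-|\xi|^2|\geq\frac12|k-j|(k+j)$. Hence
\[
|\widehat v_j|\leq Ck^{-1}|\widehat F_j|+C|k-j|^{-1}(|\widehat g_0|+|\widehat g_1|).
\]
By (5.2), these modes contribute $O(N/k)$ to the norm of $v$. The frequencies $|\xi|^2>k/4$ contribute at most $2k^{-1/2}\|\nabla_xv\|$. Also $|1-\gamma(\xi)|\leq C|\xi|/\sqrt k$. Therefore $\|v-U\phi_n\|_{L^2(S)}\leq Ck^{-1/2}N$. Outside $\Sigma$, $U$ is $O(N/k)$ in $L^2$ by (5.3). Outside $S$, so is $u$ by (4.1). This proves (4.2).

\bigskip

Applying $\Gamma$ to (5.4), we get
\begin{equation}
-(\Delta_x+k^2-n^2)U=\Gamma(1_\Sigma f_n)+T,\qquad T=e^{4\Delta_x/k}q. \tag{5.5}
\end{equation}
Here $q$ is the convolution of $k^{(d-1)/2}\varrho(\sqrt k\,\cdot)$ with $(1-1_\Sigma)F_n+\phi_n'(0)g_0-\phi_n'(\pi)g_1$. By (5.2), and the rapid decay of $\widehat\varrho(\xi/\sqrt k)$ for $|\xi|>\Lambda$, we have $\|q\|\leq CN$. The support of $q$ lies in a fixed ball and in $\{D\leq k^{-1/2}\}$. Since $D$ is $1$-Lipschitz, Young's inequality for the Gaussian kernel gives
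\begin{equation}
\|(1+|x|)\,e^{\sqrt kD}\,T\|\leq CN. \tag{5.6}
\end{equation}
Multiply (5.5) by $x\cdot\nabla\bar U+\frac{d-1}2\bar U$, integrate and take the real part. The weights in (5.3) and (5.6) cancel, and we find
\[
\|\nabla U\|^2\leq C\|f\|\,\|U\|_{H^1}+Ck^{-1/2}N^2.
\]
Poincar\'e's inequality gives $\|U\|\leq C\|\nabla U\|+C\|U\|_{L^2(\R^{d-1}\setminus\Sigma)}$, and (4.3) follows.

\bigskip

Finally, multiply (5.5) by $\psi$ and use Green's formula in $\Sigma$. Three errors appear. The first is $\int_{\partial\Sigma}U\partial_\nu\psi$. The trace inequality outside $\Sigma$ and (5.3) give
\[
\|U\|^2_{L^2(\partial\Sigma)}\leq C\|U\|_{L^2(\R^{d-1}\setminus\Sigma)}\|U\|_{H^1(\R^{d-1}\setminus\overline\Sigma)}\leq Ck^{-3/2}N^2.
\]
The second is $\int_\Sigma T\psi$. By the Poincar\'e and trace inequalities, $\|\psi\|_{L^2(\Sigma\cap\{D<t\})}\leq Ct^{3/2}\|\psi\|_{H^2}$. So $\|e^{-\sqrt kD}\psi\|\leq Ck^{-3/4}\|\psi\|_{H^2}$, and (5.6) applies. The third comes from replacing $\Gamma$ by the identity in $\Gamma(1_\Sigma f_n)$. It is at most $Ck^{-1/2}\|f\|\,\|\psi\|_{H^1}$. This proves (4.4).

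\section{Proof of Proposition 5.1}

We work at the lower mirror; the upper one is treated in the same way. Put
\[
\eta=\sqrt{k^2-\xi\cdot\xi},\qquad w=k^{-1}1_{\Sigma_0}\,\partial_\nu u(\cdot,0),\qquad h=\partial_yv(\cdot,0^-).
\]
By (5.1), $\partial_yv(\cdot,0^+)=h+kw$. Using in (2.2.2) a smooth field with $Z\cdot\nu\geq1$ on $\partial K$, we get $\|w\|\leq CN$. For $0\leq y\leq\pi$, variation of constants gives
\begin{equation}
\widehat v(\xi,y)=k\widehat w\,\frac{\sin\eta y}\eta+\widehat g_0\cos\eta y+\widehat h\,\frac{\sin\eta y}\eta-\int_0^y\frac{\sin\eta(y-y')}\eta\,\widehat F(\xi,y')\,dy'. \tag{6.1}
\end{equation}
The first term is the wave leaving the mirror. We begin by bounding the other terms.

\subsection{Estimate for $g_0$ and $h$ (the data beside the mirror)}

Since $0\in\Sigma$, the function $Z\cdot\nu$ in (4.1) is a positive constant on each facet other than the mirrors. On these facets, $\partial_\nu u$ is therefore $O(N)$ in $L^2$.

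Let $\delta=1/\Lambda$. Choose $\beta\in C_0^\infty(-3\delta,0)$ with $0\leq\beta\leq1$, $\beta=1$ on $(-2\delta,-\delta)$ and $|\beta^{(j)}|\leq C\delta^{-j}$ for $j=1,2$. The field $-(\delta^{-1}\int_y^0\beta)\,e_y$ is bounded and vanishes for $y\geq0$. So (2.2.2) and (4.1) give
\[
\int_{\Omega_\rho}\beta(y)\,(2|\partial_yu|^2-\mathcal L)\leq C\delta N^2.
\]
On the other hand, multiplying (1.1) by $\beta\bar u$ and using (4.1),
\[
\int_{\Omega_\rho}\beta\mathcal L=\frac12\int_{\Omega_\rho}\beta''|u|^2+\re\int_{\Omega_\rho}\beta f\bar u+O(\mathcal B/k)=O\big((\delta k)^{-2}+k^{-1}\big)N^2=O(\delta N^2).
\]
Hence
\begin{equation}
\frac1\delta\int_{-2\delta}^{-\delta}\|\partial_yv(\cdot,y)\|^2dy\leq CN^2. \tag{6.1.1}
\end{equation}

For $-2\delta<y<0$ and $|\xi|\leq\Lambda$, (5.1) gives
\[
\partial_y\widehat v=\widehat h\cos\eta y-\eta\,\widehat g_0\sin\eta y+\int_0^y\cos\eta(y-y')\,\big(\widehat m_{y'}-\widehat F(\cdot,y')\big)\,dy',
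\]
where $m_{y'}$ is the slice of $\partial_\nu u\,d\sigma_{\partial K}$ at height $y'$. The facets involved are not horizontal, so the slice of each lies in a hyperplane of $\R^{d-1}$. By Plancherel's theorem along that hyperplane, a measure with density $q$ on it has $|\cdot|_\Lambda$ at most $C\Lambda^{1/2}\|q\|_{L^2}$. By the Cauchy-Schwarz inequality in $y'$, the last integral is thus $O((\delta\Lambda)^{1/2}N)=O(N)$ in $L^2(|\xi|\leq\Lambda)$.

Since $\eta\delta$ is large, the mean square of the first two terms over $(-2\delta,-\delta)$ is at least $\frac14(|\widehat h|^2+\eta^2|\widehat g_0|^2)$. From (6.1.1) we conclude that
\begin{equation}
k|g_0|_\Lambda+|h|_\Lambda\leq CN. \tag{6.1.2}
\end{equation}
With the same bound at the upper mirror, this proves (5.2).

Define $W(\xi)=|\sin\pi\eta|$ for $|\xi|\leq\Lambda$, and $W(\xi)=1/k$ otherwise. Taking $y=\pi$ in (6.1) and recalling that $\|w\|\leq CN$, we obtain
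\begin{equation}
\|W\widehat w\|\leq CN/k. \tag{6.1.3}
\end{equation}

\subsection{Estimate for $w$ (the sum over the reflections)}

The weight $W$ vanishes at every mode of the slab with $|\xi|\leq\Lambda$. It can nevertheless be removed at complex frequencies. Write $\xi=(\xi_1,\xi')$, where $\xi'$ is absent if $d=2$.

\st{Lemma 6.1} \textit{If $q\in L^2(\R^{d-1})$ has compact support in $\{x_1\leq0\}$, then for all real $\xi$,}
\begin{equation}
|\widehat q(\xi_1+i\sqrt k,\xi')|\leq Ck^{-1/4}\big(1+|\xi|/\sqrt k\big)^6\,\|(W\widehat q)(\cdot,\xi')\|_{L^2(\R)}. \tag{6.2.1}
\end{equation}

Proof .- Fix $\xi'$ and call $t$ the first frequency variable. Let $I$ be an interval on which $|(t,\xi')|\leq\Lambda$. There,
\[
\log\frac1W=\log2+\re\sum_{p\geq1}\frac{e^{2\pi ip\eta}}p,
\]
and $e^{2\pi ip\eta}$ is the propagator of $p$ round trips between the two planes. We have $|\partial_t^2\eta|\geq1/k$. For a smooth function $\omega\geq0$, the one dimensional dispersive estimate (van der Corput's lemma, \cite[Chapter VIII]{S}) gives
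\[
\Big|\int_I\omega\,e^{2\pi ip\eta}\,dt\Big|\leq C\sqrt{k/p}\,\Big(\sup_I\omega+\int_I|\omega'|\Big).
\]
We sum over $p$, using Abel summation and Fatou's lemma. As $\sum p^{-3/2}<\infty$,
\begin{equation}
\int_I\omega\log\frac1W\,dt\leq\log2\int_I\omega+C\sqrt k\,\Big(\sup_I\omega+\int_I|\omega'|\Big). \tag{6.2.2}
\end{equation}

Take the Poisson kernel $\omega(t)=\pi^{-1}\sqrt k/((t-\xi_1)^2+k)$ and the largest possible $I$. The right side of (6.2.2) is then bounded. The complement of $I$ contributes $\log k\int_{\R\setminus I}\omega$. If $|\xi|\leq\Lambda/2$, this is $O(k^{-1/6}\log k)$. Otherwise it is at most $\log k\leq6\log(2|\xi|/\sqrt k)$. Thus
\[
\exp\int_\R\omega\log\frac1W\leq C\big(1+|\xi|/\sqrt k\big)^6 .
\]

The function $\widehat q(\cdot,\xi')$ belongs to the Hardy space $\mathcal H^2(\C_+)$ of the upper half-plane. As in Szeg\H{o}'s theorem, subharmonicity (see \cite[Chapter II]{G}) and Jensen's inequality give
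\[
|\widehat q(\xi_1+i\sqrt k,\xi')|^2\leq\exp\int_\R\omega\log|\widehat q|^2\leq\Big(\int_\R\omega\,|W\widehat q|^2\Big)\exp\Big(2\int_\R\omega\log\frac1W\Big).
\]
Since $\omega\leq k^{-1/2}$, the lemma follows.

\subsection{The estimate at the rim}

Define the reflected Gaussian beam $V$ by
\[
\widehat V(\xi,y)=b_y(\xi)\,\widehat w(\xi),\qquad b_y=\gamma\,\frac{k\sin\eta y}\eta .
\]
The symbol $b_y$ is entire. Consider it at $\xi+i\tau e_1$, with $\xi$ real and $0\leq\tau\leq\sqrt k$. Choosing $\re\eta\geq0$, we have $|\eta-k|\leq|\eta^2-k^2|/k\leq1+|\xi|^2/k$. Also $|k\eta^{-1}\sin\eta y|\leq(1+\pi|\eta-k|)e^{\pi|\eta-k|}$. Since $4-\pi>1/2$,
\begin{equation}
|b_y(\xi+i\tau e_1)|\leq Ce^{-|\xi|^2/(2k)},\qquad0\leq y\leq\pi. \tag{6.3.1}
\end{equation}

Let $\{x\cdot e\leq c\}$, with $|e|=1$, be one of the half-spaces defining $\Sigma_0$. After a rigid motion it is $\{x_1\leq0\}$. The Fourier transform of $e^{\sqrt kx_1}V$ is $\widehat V(\xi+i\sqrt ke_1,y)$. By Plancherel's theorem, (6.3.1), Lemma 6.1 and (6.1.3),
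\[
\|e^{\sqrt k(x\cdot e-c)}\partial_x^\alpha V\|_{L^2(S)}\leq Ck^{|\alpha|/2}N/k .
\]
Moreover $\|\partial_x^\alpha(\Gamma v-V)\|_{L^2(S)}\leq Ck^{|\alpha|/2}N/k$. For $|\xi|\leq\Lambda$ this follows from (6.1) and (6.1.2), and for $|\xi|>\Lambda$ from the Gaussian factor. Therefore
\[
\|\min(1,e^{\sqrt k(x\cdot e-c)})\,\partial_x^\alpha\Gamma v\|_{L^2(S)}\leq Ck^{|\alpha|/2}N/k .
\]
The same holds for the half-spaces defining $\Sigma_1$. The maximum of these finitely many weights is $e^{-\sqrt kD}$, so (5.3) follows.

\section{Proof of Theorem 3.3}

Expanding (3.4) in a Neumann series, we see that $\sigma_m-\sigma_V$ is an absolutely convergent trigonometric series with positive frequencies. The frequency $1$ has coefficient $\frac12(-1)^mP_1^2\neq0$. For real $c\neq0$, the sequence $e^{ic\sqrt n}$ has Ces\`aro mean zero. So $\sigma_m(4a\sqrt n)$ has mean $\sigma_V$, and $e^{-4ia\sqrt n}\im\sigma_m(4a\sqrt n)$ has a non-zero mean. This proves the last assertion of the theorem.

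It suffices to prove (3.5) along a subsequence of any given subsequence. We extract subsequences freely below.

\subsection{Rescaling at an edge}

Let $k=k_n$. Let $u^\circ$ be a resonant state for $\lambda_n$, even or odd under each symmetry of $K$, with $\|u^\circ\|_0=1$. Take $u,f$ from Lemma 2.1. Then $\|f\|\leq Cn^{-1/2}$ and $N\leq Cn^{1/4}$. By (4.2) and (4.7), $u$ is a multiple of $1_{\Sigma\times(0,\pi)}\varphi\phi_n$ up to $o(1)$. Hence $u^\circ$ has the parities of $\varphi\phi_n$. For fixed $j\geq0$ and $|x|<a$, it follows that
\begin{equation}
v_{n-2j}(x)=c_{n,j}\sin(\omega_jx+m\pi/2),\qquad\omega_j=\sqrt{\lambda_n^2-(n-2j)^2}, \tag{7.1.1}
\end{equation}
where $|c_{n,0}|$ is bounded above and away from zero. Put
\[
\ell=\sqrt{\pi/2k},\qquad q^\sharp(X)=\ell^{-1}q(a+\ell X),\qquad\sigma=\lim\ \ell^{-1}\Big(\frac{m\pi}{2\omega_0}-a\Big).
\]
The limit is finite by (3.3). Let $E$ be the entrywise limit of $E_m(4a\sqrt n)$. By dominated convergence, (3.5) amounts to
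\begin{equation}
\sigma=\sigma_V+\tfrac12P^TE(1-ME)^{-1}P. \tag{7.1.2}
\end{equation}

If $\|q\|\leq CN/k$, then $q^\sharp$ is bounded in $L^2$. If $q$ is polynomially bounded in $H^{-2}$ and has spectrum in $\{|\xi|\geq\Lambda\}$, then $q^\sharp\to0$ in $\mathcal S'$. The equation for $\widehat v$ on $0<y<\pi$ gives $\|h\|_{H^{-2}}\leq Ck^2N$. By (6.1.2), we may therefore assume
\[
g_0^\sharp\to\mathsf g,\qquad k^{-1}h^\sharp\to\mathsf h\qquad\text{in }\mathcal S'(\R),
\]
where $\mathsf g,\mathsf h\in L^2$ vanish for $X<0$. Their Fourier transforms converge weakly in $L^2_{loc}$. By parity, $(-1)^{n+1}g_1^\sharp\to\mathsf g$. Since $F=f$ near $x=a$, we also have $k^{-1}F^\sharp\rightharpoonup0$ in $L^2(S)$.

\subsection{No wave enters from outside}

We claim that $\mathsf h=-i\mathsf g$. Let $A(X,y)$ solve $i\pi\partial_yA=\partial_X^2A$ with $A(\cdot,-b)\in C_0^\infty(0,\infty)$. To solve for $y>-b$ we extend this datum oddly, and to solve for $y<-b$ we extend it by zero. Put
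\[
\Psi=\chi_3(x)\,\theta(y)\,e^{-iky}A\big((x-a)/\ell,y\big).
\]
Here $\chi_3$ has small support and equals $1$ near $a$, while $\theta=1$ for $y\geq-\rho_0-1$ and $\theta=0$ for $y\leq-\rho_0-2$. The function $\Psi$ is smooth in $\Omega\cap\{y<0\}$ and vanishes on the adjacent part of $\partial K_0$.

Apply Green's formula to $u$ and $\Psi$ in this region. Since $k\ell^2=\pi/2$, the term at $y=0$ tends to $\frac\pi2\int(\mathsf h+i\mathsf g)A(X,0)\,dX$. The term $\int f\Psi$ tends to zero. So does the term containing $(\Delta+k^2)(\chi_3e^{-iky}A)$, because this function is bounded and $u$ is $O(N/k)$ in $L^2(\Omega_\rho\setminus S)$.

There remains the commutator with $\theta$. On its support, $u=R_0(k)q$ with $q$ supported in $B_{\rho_0}$ and $\|q\|\leq Ck$. Inserting the kernel of $R_0(k)$ produces the phase $k(|z-z'|-y)$, where $z=(x,y)$ and $z'\in B_{\rho_0}$. Its $y$-derivative is at most $-k$. Repeated integration by parts in $y$ shows that this term tends to zero as well. The functions $A(\cdot,0)$ are dense in $L^2(0,\infty)$, and the claim follows.

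\subsection{The limit equation}

Let $s=\ell\xi$ be the variable dual to $X$. Then $\pi\eta=\pi n-s^2+o(1)$, locally uniformly for complex $s$. By Hurwitz's theorem, $\log W(s/\ell)\to\log|\sin s^2|$ in $L^1_{loc}(\R)$. By (6.2.2),
\[
\int_{|s|>L}|\log W(s/\ell)|\,\frac{ds}{1+s^2}\leq\frac CL+o(1).
\]
So the convergence holds in $L^1((1+s^2)^{-1}ds)$. By Kolmogorov's theorem on conjugate functions \cite[Chapter III]{G}, the normalized outer functions $O_n$ of modulus $W(s/\ell)$ converge, locally in measure, to the outer function $O_\infty$ of modulus $|\sin s^2|$.

By (6.1.3), $O_n\widehat{w^\sharp}$ is bounded in $\mathcal H^2(\C_+)$. Write its weak limit as $2iO_\infty\mathsf f$. Then $\mathsf f$ lies in the Smirnov class of $\C_+$, and $\widehat{w^\sharp}\rightharpoonup2i\mathsf f$ in $L^2$ on compact sets where $\sin s^2\neq0$. Let $G=\widehat{\mathsf g}\in\mathcal H^2(\C_-)$. Passing to the limit in (6.1) at $y=\pi$, we get
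\[
-G=G\cos s^2-(2i\mathsf f-iG)\sin s^2,
\]
that is
\begin{equation}
(1-e^{-is^2})\,\mathsf f=G\qquad\text{a.e. on }\R. \tag{7.3.1}
\end{equation}
By Appendix B, $G$ is entire, the sequences $\alpha^\pm_j=s_j^{-1/2}G(\pm s_j)$ lie in $\ell^2$, and
\begin{equation}
\alpha^-=e^{i\pi/4}G(0)P+M\alpha^+,\qquad iG'(0)=\sigma_VG(0)+\tfrac12e^{-i\pi/4}P^T\alpha^+. \tag{7.3.2}
\end{equation}

\subsection{The modes between the mirrors}

Fix $j\geq0$, and put $s_0=0$ and $\xi_*^2=k^2-(n-2j)^2$. Since $\gamma$ is even and positive, $|1-\gamma(\xi)/\gamma(\xi_*)|\leq C_j|\xi^2-\xi_*^2|/k$. By (5.4) and (5.2),
\[
|v_{n-2j}-\gamma(\xi_*)^{-1}\Gamma v_{n-2j}|_\Lambda\leq C_jN/k .
\]
In view of (5.3), we may assume that $v_{n-2j}^\sharp$ converges in distributions to some $\mathsf v_j$ which lies in $L^2(0,\infty)$. By (5.4),
\[
\mathsf v_j''+s_j^2\mathsf v_j=-\sqrt{2\pi}\,\mathsf g .
\]
The Fourier transform of $1_{X>0}\mathsf v_j$ is $(\mathsf v_j'(0)+is\mathsf v_j(0)-\sqrt{2\pi}G(s))/(s_j^2-s^2)$, and it is square integrable. Hence
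\[
\sqrt{2\pi}\,G(\pm s_j)=\mathsf v_j'(0)\pm is_j\mathsf v_j(0),\qquad\sqrt{2\pi}\,G'(0)=i\mathsf v_0(0).
\]

For $X<0$, (7.1.1) shows that $\mathsf v_0$ is a non-zero multiple of $X-\sigma$. Thus $G(0)\neq0$ and $\sigma=iG'(0)/G(0)$. For $j\geq1$ and $X<0$, $\mathsf v_j$ is a multiple of $\sin(s_jX+\vartheta_j)$, where $e^{2i\vartheta_j}=E_{jj}$ because $\omega_j=2\sqrt{nj}+o(1)$. Thus $\alpha^+=E\alpha^-$. Inserting these relations in (7.3.2) gives (7.1.2), and Theorem 3.3 is proved.

\bigskip

Setting $\alpha^+=0$ in (7.3.2) would give (1.3). The correction in (3.4) is thus due to the modes diffracted at one edge which reach the other edge.

\section*{Appendix A}

We need some properties of the classical Wiener-Hopf factor $\mathcal K$. The constant in (A2) is the one found in \cite{Va}.

\st{Lemma A} \textit{The function $\mathcal K$ extends to an entire function, and}
\begin{gather}
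\mathcal K(s)\mathcal K(-s)=1-e^{-is^2},\qquad|\mathcal K(s)|\asymp\min(1,|s|)\ \text{ on }\overline\Pi, \tag{A1}\\
\mathcal K(s)=e^{-i\pi/4}s\,\big(1+i\sigma_Vs+O(s^2)\big). \tag{A2}
\end{gather}
\textit{The matrix $(|M_{jl}|)$ has norm less than one on $\ell^2$.}

\bigskip

Proof .- Let $\tau=e^{i\pi/4}s$ and $L(t)=\log\big((1-e^{-t^2})(1+t^2)/t^2\big)$. Then
\[
\mathcal K(s)=\frac\tau{\tau+i}\exp\Big(\frac1{2\pi i}\int_\R\frac{L(t)}{t-\tau}\,dt\Big).
\]
The function $L$ is even, and it is holomorphic and $O((1+|t|)^{-2})$ in a strip around $\R$. Shifting the contour continues $\mathcal K$ across $\partial\Pi$ and gives the bounds in (A1). Plemelj's formula gives the product identity on $\partial\Pi$, and this identity continues $\mathcal K$ to $\C$.

Next,
\[
\log\frac{\mathcal K(s)}{-i\tau}=\frac\tau{2\pi i}\int_\R\log\Big(\frac{1-e^{-t^2}}{t^2}\Big)\frac{dt}{t^2-\tau^2}.
\]
Let $\tau\to0$ along the imaginary axis. After an integration by parts, the limit of the integral is
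\[
2\int_0^\infty u^{-1/2}\Big(\frac1{e^u-1}-\frac1u\Big)du=2\sqrt\pi\,\zeta(1/2).
\]
This is (A2).

For $s=s_j$, the number $\tau^2$ is imaginary, so $|\tau/(t^2-\tau^2)|\leq1/s_j$. Hence
\[
\log|\mathcal K(s_j)|\leq\frac1{2\pi s_j}\int_\R|\log(1-e^{-t^2})|\,dt=\frac{\sqrt\pi\,\zeta(3/2)}{2\pi s_j}<0.3 .
\]
It follows that $|M_{jl}|\leq e^{0.6}(4\pi)^{-1}(jl)^{-1/4}(\sqrt j+\sqrt l)^{-1}$. Comparison with an integral gives $\sum_l|M_{jl}|\,l^{-1/2}\leq\frac12e^{0.6}j^{-1/2}$. By Schur's test, the norm is at most $\frac12e^{0.6}<1$.

\section*{Appendix B}

Here we solve the limit equation of Section 7.3.

\st{Lemma B} \textit{Let $\mathsf f$ belong to the Smirnov class of $\C_+$, let $G\in\mathcal H^2(\C_-)$, and assume (7.3.1). Then $G$ extends to an entire function, $\alpha^\pm\in\ell^2$, and (7.3.2) holds.}

\bigskip

Proof .- By (A1), $\mathcal K$ is bounded on $\C_+$, and so is $\mathcal K^*(s)=\overline{\mathcal K(-\bar s)}$. The function $J=\mathcal K\mathcal K^*\mathsf f$ is in the Smirnov class and has boundary modulus $|G|$. So $J\in\mathcal H^2(\C_+)$. Set $J=G$ on $\C_-$, and define
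\[
G=(1-e^{-is^2})\,\mathsf f=\frac{\mathcal K(-s)}{\mathcal K^*(s)}\,J\qquad\text{on }\C_+ .
\]
By (A1), $|G|\leq C|J|$ in the region $|\im s|\leq(1+|\re s|)^{-1}$. The maximal function $J_*(t)=\sup_{\tau\neq0}|J(t+i\tau)|$ lies in $L^2(\R)$. The two boundary values of $G$ agree, so $G$ is entire by Morera's theorem. The mean value inequality on the disjoint discs of radius $1/(4s_j)$ centred at $\pm s_j$ gives $\sum_j|G(\pm s_j)|^2/s_j\leq C\|J_*\|^2$.

Let $Q(s)=G(s)/\mathcal K(-s)$. On $\C_+$ it equals $\mathcal K\mathsf f$, so its only possible poles are simple poles at $0$ and at the points $s_j$. On the circles $|s|^2=(2l+1)\pi$, the function $|1-e^{-is^2}|$ is bounded below, and hence so is $|\mathcal K|$. There we have $|Q|\leq C|J|\leq C|\im s|^{-1/2}$. The mean of $|Q|$ over these circles thus tends to zero. The residue theorem, with (A1) and (A2), yields
\[
G(s)=\mathcal K(-s)\Big(-\frac{e^{i\pi/4}G(0)}s+\sum_{j\geq1}\frac{\mathcal K(s_j)G(s_j)}{2is_j\,(s-s_j)}\Big).
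\]
Evaluating at $s=-s_l$ gives the first relation in (7.3.2). Differentiating at $s=0$ gives the second.

\end{document}
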